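\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\sG}{\mathsf G}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\RE}{\operatorname{Re}}

\begin{document}

\title[The Alon Bound for All Covers]{On the Relativized Alon Bound for All Covers: Kazhdan Groups with Optimal Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedman and Kohler proved that most covers of large degree of a regular graph satisfy Alon's eigenvalue bound. The bound does fail for some covers, because of subgraphs known as tangles. We show that all failures can be eliminated by adding relations to the fundamental group, while keeping the group infinite.

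Our first main theorem gives infinite hyperbolic Kazhdan groups that tend to a free group, and {\em all} of whose unitary representations without invariant vectors converge strongly to the regular representation of the free group. Thus a finite graph can be made into a finite $2$-complex, with infinite fundamental group, every connected cover of which satisfies the relativized Alon bound.

Our second main theorem has no error term. There is an infinite, finitely generated group $\Gamma$ all of whose unitary representations without invariant vectors are weakly equivalent to its regular representation. So $C^*(\Gamma)=\CC\oplus C^*_r(\Gamma)$ with $C^*_r(\Gamma)$ simple, and every nontrivial Schreier graph of $\Gamma$ is exactly Ramanujan relative to the Cayley graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The goal of this article is to construct groups for which the optimal spectral gap is a property of the group itself. It then holds for every cover, every action and every unitary representation, with no exceptional set.

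\subsection{Historical Context}

Alon conjectured that the nontrivial eigenvalues of a random $d$-regular graph are at most $2\sqrt{d-1}+\epsilon$, and Friedman \cite{Fri} proved this. Friedman and Kohler \cite{FK} proved the relative version, for the new eigenvalues of a random cover of a regular base graph. Bordenave and Collins \cite{BC} handled every base graph, by proving that random permutation representations of a free group converge strongly. Finer results appear in \cite{CGTV,HMY}.

These theorems must have exceptions. A main theme of \cite{FK} is that a subgraph whose non-backtracking growth rate exceeds $\sqrt{d-1}$, a {\em tangle}, forces a large new eigenvalue. In algebraic terms, a free group has many proper subgroups with more than half of its growth exponent.

Property (T), which Margulis \cite{Mar} used to build expanders, has no exceptions: a single gap serves for all representations without invariant vectors. The known gaps, however, are far from optimal. For a triangular presentation with $d$ generators and $d^{3/2-o(1)}$ random relators, \.Zuk's criterion \cite{Zuk} bounds the Markov operator by about $d^{-1/4}$, whereas Alon's bound is about $2d^{-1/2}$. Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}, building on \cite{BT}, reach $d^{-1/2+o(1)}$ as $d\to\infty$ by passing to larger generating sets. Ollivier \cite{OllC} obtains nearly Alon's bound in random groups, but only for the regular representation. Our first theorem obtains it for all representations at once, in each fixed even degree.

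Our second theorem concerns $C^*$-algebras. For a Kazhdan group $\Gamma$, the algebra $C^*(\Gamma)$ always maps onto $\CC\oplus C_r^*(\Gamma)$. It is natural to ask whether this map can be an isomorphism when $\Gamma$ is infinite, that is, whether $\Gamma$ can lack any further ``exotic'' completion; see \cite{H07,KS,BG} for background. We know of no earlier example, nor of an earlier infinite group whose full $C^*$-algebra has finitely many ideals.

One limitation should be stated. We do not know whether the groups in the first theorem have nontrivial finite quotients, and the group in the second has none. So we obtain no new finite expanders.

\subsection{The Method and Its Sources}

To bound the norm of a sum of $N$ group elements by about $N^{1/2}$, we distribute the elements at random over the edges of complete graphs with slightly fewer than $N^{1/2}$ vertices. We then declare every cycle of these graphs to be a relation. The norm bound comes from the positivity of a Gram matrix, as in \.Zuk's criterion.

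The main work is to show that the group survives, since these relations lie just below the threshold for collapse. Here we follow the density method of Gromov \cite{Gro93} and Ollivier \cite{OllS}, and we borrow Ollivier's device of ordering relators by multiplicity. Their theorems concern independent relators and do not cover ours, so we give a full proof. Iterating quotients of hyperbolic groups to reach a limit is a technique of Gromov \cite{Gro87} and Olshanskii \cite{Ols}.

\subsection{Organization of This Article}

Section~\ref{se_basic} gives terminology and the results that we quote. Section~\ref{se_main} states the main theorems and derives them from a Quotient Theorem. Section~\ref{se_boxes} reduces the latter to a statement about product sets of words. That statement is proved in Sections~\ref{se_model}--\ref{se_end}.

\section{Basic Terminology}\label{se_basic}

\subsection{Basic Notation and Conventions}

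A {\em representation} is a unitary representation on a nonzero Hilbert space. We write $\lambda_H$, or just $\lambda$, for the regular representation of $H$, and $F_r$ for the free group of rank $r$. Elements of $\CC H$ are finitely supported functions on $H$, and $1_A$ is the indicator function of $A\subset H$. A representation of a quotient of $H$ is also regarded as a representation of $H$. For a finite nonempty list $T$ of elements of $H$, we let $\nu_T\in\CC H$ be their average.

\begin{definition}
We let $\cC$ be the class of hyperbolic groups that are fundamental groups of finite aspherical $2$-complexes.
\end{definition}

Groups in $\cC$ are torsion-free, and $\cC$ is closed under free products. A hyperbolic group $H$ comes with a fixed finite symmetric generating set, a word length $|\cdot|$, and balls $\Ball(n)$. We fix $b$ such that there are at most $e^{bn}$ words of length at most $n$.

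\subsection{Covers and New Spectrum}

Let $B$ be a finite connected graph with fundamental group $F_r$. A connected cover $G\to B$ corresponds to a transitive $F_r$-set $\Omega$. There is a self-adjoint matrix $a_B$ over $\CC F_r$, indexed by the vertices of $B$, whose image in the permutation representation on $\ell^2(\Omega)$ is the adjacency operator of $G$.

\begin{definition}
The {\em new spectrum} of $G$ is the spectrum of $a_B$ on the orthogonal complement of the invariant vectors in $\ell^2(\Omega)$.
\end{definition}

For finite $G$ this is the notion used in \cite{FK}. For infinite $G$ it is the entire spectrum.

\subsection{Results That We Quote}

In (F1)--(F6), $H$ is a non-elementary hyperbolic group.

\begin{enumerate}
\item[(F1)] Each element of $H$ has a {\em normal form}, its lexicographically least geodesic word. Subwords of normal forms are normal forms, and the normal forms are recognized by a deterministic finite automaton \cite{Ep}.

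\item[(F2)] (Rapid decay \cite{Jol,H88}.) There is a polynomial $P$ with $\|\lambda(f)\|\le P(n)\|f\|_2$ for all $f$ supported in $\Ball(n)$.

\item[(F3)] (Ancona's inequality \cite{An}, \cite[\S27]{Wo}.) Let $\mu\ge0$ be symmetric, finitely supported, and positive on the generators. Let $\sigma>\|\lambda(\mu)\|$, and set $\sG=\sum_{k\ge0}\sigma^{-k}\mu^{*k}\in\ell^2(H)$. There is a $C$ such that $\sG(gh)\le C\,\sG(g)\sG(h)$ whenever $|gh|=|g|+|h|$.

\item[(F4)] If $H$ is torsion-free, then each $h\ne1$ has cyclic centralizer, and $|h^i|\ge c|i|$ for all $i$, where $c>0$ depends only on $H$ \cite[III.$\Gamma$.3]{BH}.

\item[(F5)] (Powers averaging \cite{Pow,H88}.) If $H$ is torsion-free, $x\in\CC H$ and $\epsilon>0$, then some average $x'$ of conjugates of $x$ satisfies $\|\lambda(x')-x(1)\|<\epsilon$. In particular, $C^*_r(H)$ is simple.

\item[(F6)] \cite[Theorem 2]{Ols}. Suppose that $H$ is torsion-free, and fix finitely many non-elementary subgroups and a finite subset. Then $H$ has a non-elementary hyperbolic quotient onto which each of the subgroups maps, and into which the subset injects.

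\item[(F7)] (Local-to-global principle \cite{Gro87,Pap}, \cite[Theorem 60]{OllI}.) For each $C$ there are $n_0$ and $C'$, depending only on $C$, with the following property. Consider a finite presentation whose relators have length at most four. If each trivial word of area at most $n_0$ has area at most $C$ times its length, then every trivial word has area at most $C'$ times its length.

\item[(F8)] There is an infinite group $K\in\cC$ with property (T), such as a random group at a density between $1/3$ and $1/2$ \cite{Zuk,KK,OllI}.
\end{enumerate}

We fix such a $K$. By taking a high power of a lazy simple random walk, we also fix a list $T_K$ in $K$ such that $\|\pi(\nu_{T_K})\|\le1/4$ for each representation $\pi$ of $K$ without invariant vectors.

\section{Main Theorems in This Article}\label{se_main}

\subsection{The First Main Theorem}

\begin{theorem}\label{th_first}
For each $r\ge2$ there are infinite hyperbolic quotients $\Gamma_n$ of $F_r$ with property (T), such that the ball of radius $n$ in $F_r$ injects into $\Gamma_n$, and the following holds. If $\pi_n$ is any representation of $\Gamma_n$ without invariant vectors, then
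$$
\lim_{n\to\infty}\|\pi_n(x)\|=\|\lambda_{F_r}(x)\|\qquad\text{for all }x\in\CC F_r.
$$
\end{theorem}

Since the $\pi_n$ are arbitrary, the convergence is uniform over them. In particular, for large $n$, every Schreier graph of $\Gamma_n$ has its nontrivial spectrum bounded in absolute value by $2\sqrt{2r-1}+\epsilon$. Here is the form for a general base graph.

\begin{corollary}\label{co_covers}
Let $B$ be a finite connected graph whose fundamental group is free of rank at least two, and let $\epsilon>0$. There is a finite set of closed walks in $B$ with the following properties. Call a connected cover {\em admissible} if every lift of each of these walks is closed.
\begin{enumerate}
\item There is an infinite admissible cover of girth at least $1/\epsilon$.
\item The new spectrum of every admissible cover of degree greater than one is within Hausdorff distance $\epsilon$ of the spectrum of the universal cover of $B$.
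\end{enumerate}
\end{corollary}

\subsection{The Second Main Theorem}

\begin{theorem}\label{th_second}
There is an infinite, finitely generated, torsion-free group $\Gamma$ with property (T) such that
$$
\|\pi(x)\|=\|\lambda_\Gamma(x)\|
$$
for every $x\in\CC\Gamma$ and every representation $\pi$ of $\Gamma$ without invariant vectors. Equivalently,
$$
C^*(\Gamma)=\CC\oplus C_r^*(\Gamma)
$$
and $C_r^*(\Gamma)$ is simple.
\end{theorem}

So the primitive ideal space of $C^*(\Gamma)$ has exactly two points. For every finite generating set, every Schreier graph with more than one vertex has the same spectrum as the Cayley graph. Likewise, every ergodic probability-preserving action on a nontrivial space has exactly the spectral gap of the regular representation.

The theorem forces $\Gamma$ to be an unusual group. A proper subgroup $\Lambda$ has infinite index, since $C_r^*(\Gamma)$ has no finite-dimensional representation. Hence $\ell^2(\Gamma/\Lambda)$ is weakly equivalent to $\lambda_\Gamma$. It follows that every proper subgroup is amenable, and that $\Gamma$ is simple.

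\subsection{The Quotient Theorem}

Both main theorems follow from the next result, whose proof takes up the rest of this article.

\begin{theorem}\label{th_quot}
Let $H\in\cC$ be non-elementary. Fix a finite nonempty list $T$ in $H$, a finite set $E\subset H$, finitely many elements $x_i\in\CC H$, and $\epsilon>0$. Then $H$ has a quotient $H'\in\cC$, into which $E$ injects, such that
$$
\|\pi(x_i)\|\le\|\lambda_H(x_i)\|+\epsilon
$$
for all $i$ and all representations $\pi$ of $H'$ with $\|\pi(\nu_T)\|\le1/4$.
\end{theorem}

\subsection{Proofs of the Main Theorems from the Quotient Theorem}

\begin{proof}[Proof of Theorem~\ref{th_first}]
List the elements of $\CC F_r$ with Gaussian rational coefficients as $x_1,x_2,\ldots$. Let $H=F_r*K$, so that $\|\lambda_H(x_i)\|=\|\lambda_{F_r}(x_i)\|$. Apply Theorem~\ref{th_quot} with $T=T_K$, the elements $x_1,\ldots,x_n$, and $\epsilon=1/n$. Take $E$ to contain the ball of radius $n$ in $F_r$, and to be large enough that the images of $F_r$ and $K$ in $H'$ are nonabelian. These images are then non-elementary, as $H'$ is torsion-free.

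By (F6), $H'$ has an infinite hyperbolic quotient $\Gamma_n$ onto which both $F_r$ and $K$ map, and into which $E$ injects. It has property (T), being a quotient of $K$. A representation $\pi_n$ of $\Gamma_n$ without invariant vectors has no $K$-invariant vectors, so Theorem~\ref{th_quot} applies to it. By density,
$$
\limsup_n\|\pi_n(x)\|\le\|\lambda_{F_r}(x)\|\qquad\text{for all }x\in\CC F_r.
$$
Therefore any subsequence of the $\pi_n$ defines a unital $*$-homomorphism from $C_r^*(F_r)$ to the algebra of bounded sequences of operators modulo null sequences. This map is isometric, since $C_r^*(F_r)$ is simple. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_covers}]
The homomorphisms above remain isometric on matrices. So $\|f(\pi_n(a_B))\|\to\|f(\lambda(a_B))\|$ for every continuous $f$, and the spectra converge in Hausdorff distance. As the $\pi_n$ are arbitrary, the convergence is uniform. Take $n$ large, and take closed walks representing a finite set of defining relators of $\Gamma_n$. Admissible covers then correspond to transitive $\Gamma_n$-sets, which gives (2). The regular $\Gamma_n$-set gives (1).
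\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_second}]
Let $H_0=K$, and list the elements of $\CC K$ with Gaussian rational coefficients as $x_1,x_2,\ldots$. Suppose that we have a nontrivial quotient $H_{n-1}\in\cC$ of $K$. It is torsion-free and has property (T), so it is non-elementary. Regard the $x_i$ as elements of $\CC H_{n-1}$. For $i\le n$, choose
\begin{itemize}
\item an average $x_i'$ of conjugates of $x_i$ with $\|\lambda_{H_{n-1}}(x_i')-x_i(1)\|<1/n$, by (F5);
\item a finitely supported unit vector $\xi_i\in\ell^2(H_{n-1})$ with $\|x_i*\xi_i\|_2\ge\|\lambda_{H_{n-1}}(x_i)\|-1/n$.
\end{itemize}
Let $E_n\subset H_{n-1}$ be a finite set containing the identity, some other element, the image of $E_{n-1}$, and the supports of these $x_i$, $\xi_i$ and $x_i*\xi_i$. Obtain $H_n$ from Theorem~\ref{th_quot}, using the image of $T_K$, the set $E_n$, the elements $x_i$ and $x_i'-x_i(1)$ for $i\le n$, and $\epsilon=1/n$.

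Let $\Gamma$ be the direct limit of the $H_n$. Each $E_n$ injects into $\Gamma$. So $\Gamma$ is a nontrivial torsion-free quotient of $K$, and is therefore infinite with property (T). If $\pi$ is a representation of $\Gamma$ without invariant vectors and $i\le n$, then
$$
\|\pi(x_i)\|\le\|\lambda_{H_{n-1}}(x_i)\|+1/n\le\|\lambda_\Gamma(x_i)\|+2/n.
$$
Hence $\pi$ factors through $C^*_r(\Gamma)$.

Taking $\pi=\lambda_\Gamma$ also gives $\|\lambda_\Gamma(x_i')-x_i(1)\|\le2/n$, and the coefficient $x_i(1)$ is the same in $\Gamma$ as in $H_{n-1}$. By density, each $a\in C_r^*(\Gamma)$ has averages of conjugates arbitrarily close to its canonical trace. This trace is faithful, so every nonzero closed ideal contains an invertible element. Thus $C^*_r(\Gamma)$ is simple, and $\pi$ is isometric on it.

Finally, every representation is the direct sum of its invariant vectors and their complement. The trivial representation is not weakly contained in $\lambda_\Gamma$, and so $C^*(\Gamma)=\CC\oplus C_r^*(\Gamma)$.
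\end{proof}

\section{Boxes and Targets}\label{se_boxes}

In this section we reduce the Quotient Theorem to a norm bound for sums over sets of words with a product structure.

\subsection{The Box Theorem}

\begin{definition}
An {\em $(L_0,L)$-box} is a nonempty set of normal forms of length at most $L$ that has the form $Q=W_1W_2\cdots W_N$, where each $W_i$ is a set of words of a common length at most $L_0$. We call the $W_i$ its {\em blocks}, and we identify $Q$ with a subset of $H$. An {\em $(L_0,L)$-target} is a subset $A$ of a specified such box $Q$, with $\#A\ge\#Q/2$.
\end{definition}

\begin{theorem}\label{th_box}
Let $H,T,E$ be as in Theorem~\ref{th_quot}, and let $0<\eta<1$. There is a $\theta>0$ such that the following holds for each $L_0$ and all sufficiently large $L$. Set $R=\lceil e^{\eta L}\rceil$. For any family of at most $e^{\theta L}$ many $(L_0,L)$-targets, $H$ has a quotient $H'\in\cC$, into which $E$ injects, such that
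\begin{equation}\label{eq_box}
\|\pi(1_A)\|\le36\,(R\,\#A)^{1/2}
\end{equation}
for each target $A$ in the family and each representation $\pi$ of $H'$ with $\|\pi(\nu_T)\|\le1/4$.
\end{theorem}

It is important that $\theta$ does not depend on $L_0$.

\subsection{The Box Theorem Implies the Quotient Theorem}

We treat one element $x$. For several, use the same $\eta,L_0,L$ and pool their targets. Replacing $x$ by $x^*x$, we may assume that $x$ is self-adjoint. Fix a small $\beta>0$.

\medskip\noindent{\em Domination by a Green function.}
We have $\|x^j\|_2\le\|\lambda(x)\|^j$. By (F2), applied to the pointwise absolute value $|x^j|$, there are an integer $j$ and a function $\mu\ge|x^j|$ as in (F3) with
$$
\|\lambda(\mu)\|<\sigma:=(\|\lambda(x)\|+\beta)^j.
$$
Let $\mu$ be supported in $\Ball(c)$. Choose $\eta\in(0,1)$ with $e^{2c\eta}\le1+\beta$, and let $\theta\le\eta$ be as in Theorem~\ref{th_box}. Given $L$, put $k=\lfloor L/c\rfloor$ and $y=x^{jk}$. Then $y$ is supported in $\Ball(L)$, and
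$$
|y|\le\mu^{*k}\le\sigma^k\sG.
$$

\medskip\noindent{\em Partition into boxes.}
Cut each normal form of length at most $L$ into pieces of length $L_0$, the last possibly shorter. Its {\em type} records its length, the state of the automaton (F1) at the end of each piece, and $\lfloor\log_2\sG(w)\rfloor$ for each piece $w$. The normal forms of a given type form a box $Q=W_1\cdots W_N$, with $N\le L/L_0+1$.

On $\Ball(L_0)$ we have $e^{-O(L_0)}\le\sG\le\|\sG\|_2$. So there are at most $(L+1)\,O(L_0)^{L/L_0+1}$ types. On a block $W_i$ the function $\sG$ varies by a factor of at most two, and hence $\sG\le2\|\sG\|_2(\#W_i)^{-1/2}$ there. By (F3), $\sG\le O(1)^N(\#Q)^{-1/2}$ on $Q$.

The implied constants do not depend on $L_0$. So we can fix $L_0$ such that, for large $L$, there are at most $e^{\theta L/2}$ boxes, and on each of them
$$
|y|\le M_Q:=\sigma^ke^{\theta L/2}(\#Q)^{-1/2}.
$$

\medskip\noindent{\em Passing to targets.}
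On a box $Q$, expand the real and imaginary parts of $y/M_Q$ in binary, to $O(L)$ digits. This writes $y\,1_Q/M_Q$ as a linear combination of $O(L)$ indicator functions of subsets of $Q$, plus an error of $\ell^1$ norm at most one. The absolute values of the coefficients have bounded sum. For each $A\subset Q$, either $A$ or $Q\setminus A$ is a target, and $1_A=1_Q-1_{Q\setminus A}$. So we may assume that all the subsets are targets.

In total there are $O(L)e^{\theta L/2}\le e^{\theta L}$ targets. Apply Theorem~\ref{th_box} to them and sum \eqref{eq_box}. For large $L$,
$$
\|\pi(x)\|^{jk}=\|\pi(y)\|\le O(1)\,\sigma^ke^{\theta L}R^{1/2}\le\sigma^ke^{2c\eta k}.
$$
Hence $\|\pi(x)\|\le(\|\lambda(x)\|+\beta)(1+\beta)$. Taking $\beta$ small proves Theorem~\ref{th_quot}. \qed

\section{The Random Model}\label{se_model}

We now begin the proof of Theorem~\ref{th_box}. If $\#A<R$ then \eqref{eq_box} is trivial, so we discard such targets.

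\subsection{Gadgets, Rounds and Cells}

\begin{definition}
For each target $A$ and each entry $t$ of $T$ we form a {\em gadget}, as follows. Put
$$
a=\bigl\lfloor(\#A/R)^{1/2}\bigr\rfloor\ge1.
$$
The gadget consists of $R$ disjoint complete graphs, called {\em rounds}. Each round has $2a$ linearly ordered vertices, split into a first half and a second half. The edges of a round are called {\em cells}. A cell is a {\em cross} cell if it joins the two halves, and otherwise it is an {\em inner} cell.

Choose a uniformly random injection from the $Ra^2$ cross cells of the gadget to $A$, and another from its $Ra(a-1)$ inner cells to $A$. All injections, in all gadgets, are independent. The image $w$ of a cell is its {\em word}. Orient each cell from its smaller vertex to its larger one. Its {\em label} is $w$ if it is a cross cell, and $wt$ if it is an inner cell.
\end{definition}

Let $H'$ be the quotient of $H$ by the labels of all closed walks in all rounds.

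\subsection{The Norm Bound}

\begin{lemma}\label{le_norm}
For every outcome of the random choices, $H'$ satisfies \eqref{eq_box}.
\end{lemma}

\begin{proof}
In each round we can choose elements $z_v\in H'$ such that $z_v^{-1}z_{v'}$ is the label $h_{vv'}$ of the cell $v<v'$. Let $\xi$ be a unit vector and let $|\zeta|=1$. Expanding
$$
\Bigl\|\sum_{v\text{ in the first half}}\pi(z_v)\xi-\zeta\sum_{v\text{ in the second half}}\pi(z_v)\xi\Bigr\|^2\ge0
$$
gives
$$
\RE\,\zeta\sum_{\rm cross}\langle\pi(h_{vv'})\xi,\xi\rangle\le a+\RE\sum_{\rm inner}\langle\pi(h_{vv'})\xi,\xi\rangle .
$$
Sum this over the $R$ rounds of the gadget $(A,t)$. Each of its two injections misses at most $R(a+1)^2-Ra(a-1)\le4Ra$ elements of $A$. Therefore
$$
\RE\,\zeta\langle\pi(1_A)\xi,\xi\rangle\le9Ra+\RE\langle\pi(1_A)\pi(t)\xi,\xi\rangle .
$$
Averaging over $t$ shows that the numerical radius of $\pi(1_A)$ is at most $9Ra+\|\pi(1_A)\|/4$. The norm of an operator is at most twice its numerical radius. Hence $\|\pi(1_A)\|\le36Ra\le36(R\,\#A)^{1/2}$.
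\end{proof}

It remains to show that, with positive probability, $H'\in\cC$ and $E$ injects into $H'$.

\section{Diagrams, Leaves and Reduction}\label{se_diagrams}

We fix the constants
$$
C_0=12(b+1)/\eta,\qquad\gamma=1/(4C_0).
$$

\subsection{A Presentation with Short Relators}

Let $S=\Ball(L)$, which contains $T$ for large $L$. For each vertex $v$ of each round introduce a letter $z_v$, called a {\em spoke}. Consider the presentation whose generators are the elements of $S$ and the spokes, with the following relators:
\begin{enumerate}
\item {\em triangles}: all words of length three in $S^{\pm1}$ that are trivial in $H$;
\item {\em squares}: $z_v\,1\,z_v^{-1}\,1$, where $1\in S$ is the identity;
\item for each cell $v<v'$ with word $w$ and label $wt$, the relator $z_v\,w\,t\,z_{v'}^{-1}$. Here we take $t=1$ for a cross cell.
\end{enumerate}
For large $L$, (1) and (2) present the free product $H^+$ of $H$ and the free group on the spokes. All the relators together present a group $\Pi$. It is the free product of $H'$ and a free group with one generator for each round.

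Take a finite aspherical presentation complex for $H$, and wedge it with one circle for each spoke. The result, $X$, is aspherical with fundamental group $H^+$. Attach a $2$-cell for each relator (3), to obtain a complex $Y$ with fundamental group $\Pi$.

If instead the spokes of each round start at a new vertex of their own, we obtain a finite $2$-complex with fundamental group $H'$. Up to homotopy, $Y$ is the wedge of this complex with some circles. So it suffices to prove that
\begin{equation}\label{eq_goal}
\Pi\text{ is hyperbolic},\qquad\pi_2(Y)=0,\qquad E\text{ injects into }\Pi.
\end{equation}

\begin{definition}
A {\em diagram} is a cell decomposition of an oriented disc or sphere, with edges oriented and labelled by generators, in which each face reads a relator or its inverse. Faces of type (3) are {\em relation faces}. Each belongs to a cell, and has two {\em spoke sides}, a {\em word side} and a {\em $t$-side}. We require the relation faces to be embedded discs, disjoint from each other and from the boundary.
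\end{definition}

A van Kampen diagram with $n$ faces and boundary length $k$ can be thickened to a diagram with $O(n+k)$ faces, by inserting squares and triangles with sides labelled $1$. The same thickening restores the disjointness requirement whenever needed. A diagram defines a map to $Y$. This map is well defined up to homotopy, because $X$ is aspherical.

\begin{lemma}\label{le_fill}
There is a $C_1$, depending only on $H$, with the following property for large $L$. Each word of length $k\ge1$ in the generators that is trivial in $H^+$ bounds a diagram with no relation faces and at most $C_1k$ faces.
\end{lemma}

\begin{proof}
Cancelling spokes in pairs reduces the lemma to words in $S$. The word metric of $S$ is $\lceil d/L\rceil$, where $d$ is the metric of $H$. It is therefore hyperbolic with a constant independent of $L$. By Dehn's algorithm, a loop of length $k$ decomposes into at most $k$ loops of bounded length.

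A loop of bounded length can be filled with a bounded number of triangles, by Rips's contraction. Fix one of its vertices $o$. If all vertices are within distance $L$ of $o$, cone off the loop. Otherwise move a farthest vertex a distance $\lfloor L/2\rfloor$ towards $o$. By the four-point inequality, it stays within $L/2+O(1)\le L$ of both its neighbours, so the move costs two triangles. Boundedly many moves suffice.
\end{proof}

\subsection{Corridors and Leaves}

Starting from a spoke side of a relation face, we can cross squares one after another until we reach another relation face or the boundary. We call this strip a {\em corridor}. The paths along its two long sides have trivial label.

Regard each edge labelled by $h\in S$ as a segment of length $|h|$, parametrized by the normal form of $h$. Each triangle is then a geodesic triangle in $H$. Join by disjoint arcs the pairs of points on its sides that are identified in its comparison tripod. The two points of a pair are at bounded distance in $H$.

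The maximal unions of these arcs are called {\em leaves}. We ignore the finitely many leaves through half-integer points. Leaves are disjoint, and sliding along them preserves length on the edges. They can end only on word sides, on $t$-sides, or on the boundary.

In a diagram with $n$ faces, call a leaf {\em short} if it has two ends and meets edges at most $q=8n/\gamma$ times. Round the points where it meets edges to integer points. This gives the leaf a label in $H$, of length at most some $D$ depending only on $n$ and $\eta$ and $H$. For large $L$ this label lies in $S$.

The edges have total length at most $4nL$, and each leaf has at most two ends. Consequently
\begin{equation}\label{eq_long}
\text{the points of word sides on leaves that are not short have measure at most }\gamma L.
\end{equation}

\begin{definition}
A {\em band} is a maximal family of short leaves that join word sides and cross the same sequence of sides of faces. Its two {\em ends} are intervals $I,I'$ in the word sides of faces $f,f'$, and its leaves define an isometry $\iota\colon I\to I'$. If $f$ and $f'$ belong to the same cell and $\iota$ is a translation of the parameter, then we call the band {\em parallel}, and the amount of translation is its {\em shift}.
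\end{definition}

The number of bands is bounded in terms of $n$. The ends have half-integer endpoints, and the ends on any one face have disjoint interiors.

Write $w[p,p']$ for the element of $H$ read along $w$ from position $p$ to position $p'$, rounding positions to integers. If $f,f'$ have words $w,w'$, then
\begin{equation}\label{eq_band}
w[p,p']\in\Ball(D)\;w'[\iota p,\iota p']\;\Ball(D)\qquad\text{for }p,p'\in I.
\end{equation}

The {\em offset} $g\in H$ of a parallel band is the label of the following path. Start at the initial vertex of the word side of $f$, follow that side to a leaf of the band, cross the leaf, and return to the initial vertex of the word side of $f'$. Since the diagram is oriented, the faces $f,f'$ of a parallel band have opposite orientations. In particular they are distinct.

\subsection{Reduced Diagrams}

\begin{definition}
A diagram is {\em reduced} if no corridor joins two faces belonging to the same cell, and every parallel band has offset $g\ne1$.
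\end{definition}

\begin{lemma}\label{le_reduce}
There is a nondecreasing function $\varphi$, depending only on $H$ and $\eta$, with the following property for each $n$ and all large $L$. Any diagram with at most $n$ faces can be replaced by a reduced diagram with at most $\varphi(n)$ faces and the same boundary word. The two diagrams define homotopic maps to $Y$.
\end{lemma}

\begin{proof}
Suppose that the diagram is not reduced. Then two oppositely oriented faces $f,f'$ of the same cell are joined by an arc $\alpha$, which is a short leaf or runs along a corridor. Moreover, corresponding corners of $f$ and $f'$ are joined through $\alpha$ by a path that is trivial in $H^+$. These two faces cancel: a neighbourhood of $f\cup\alpha\cup f'$ is a disc whose map to $Y$ is homotopic into $X$, relative to its boundary.

Subdivide the faces that $\alpha$ crosses, and cut out this disc. Refill the disc and the subdivided faces by Lemma~\ref{le_fill}. All the labels involved are spokes or elements of $S$, and their number is bounded in terms of $n$. So the number of faces remains bounded in terms of $n$. The homotopy class is unchanged, as $X$ is aspherical. Two relation faces have disappeared, so the process stops after at most $n/2$ steps.
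\end{proof}

\section{The Counting Argument}\label{se_count}

Let $\cS$ be a set of relation faces in a diagram. We measure its boundary by two quantities:
\begin{itemize}
\item $s(\cS)$ is the number of spoke sides of faces of $\cS$ whose corridor does not lead to a face of $\cS$;
\item $u(\cS)$ is the measure of the points on word sides of faces of $\cS$ that are not joined by a band to a face of $\cS$.
\end{itemize}

\begin{proposition}\label{pr_count}
Fix $n_1$ and $L_0$, and put $\theta=\eta/(48n_1^2)$. Suppose that there are at most $e^{\theta L}$ targets. With probability tending to one as $L\to\infty$, uniformly in the targets, every set $\cS$ of relation faces in every reduced diagram with at most $n_1$ faces satisfies
\begin{equation}\label{eq_count}
\#\cS\le C_0\bigl(s(\cS)+u(\cS)/L\bigr).
\end{equation}
\end{proposition}

The constant $C_0$ does not depend on $n_1$, which is what the local-to-global principle requires.

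Here is the idea, for a set with no boundary and no repeated cells. Each vertex of a round is shared by at least two faces, and each round by at least three. So there are about $aR^{1/3}$ choices per face. Matching up the word sides has probability about $(\#A)^{-1/2}$ per face, which is about $a^{-1}R^{-1/2}$. The product of the two is $R^{-1/6}$, which is exponentially small.

In the proof, $O(\cdot)$ and $o(\cdot)$ may depend on $H,T,\eta,n_1,L_0$. We consider only bands with both ends on faces of $\cS$. We write $n=\#\cS\ge1$, $s=s(\cS)$ and $u=u(\cS)$.

\subsection{Patterns}

Let $c_1,\ldots,c_k$ be the distinct cells to which the faces of $\cS$ belong. Let $m_i$ be the number of faces of $\cS$ belonging to $c_i$, and order the cells so that $m_1\ge\cdots\ge m_k$. The {\em pattern} of $\cS$ records the following data:
\begin{itemize}
\item the index $i$ of the cell of each face;
\item the gadget of each $c_i$, and whether $c_i$ is cross or inner;
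\item which of the $c_i$ lie in a common round, and which of their vertices coincide;
\item the ends and the isometry of each band.
\end{itemize}
It does not record the actual rounds, vertices or words. There are at most $L^{O(1)}e^{n_1\theta L}$ patterns.

Let $Q_i$ be the box of the gadget of $c_i$, and set $\omega_i=\log\#Q_i$. For an interval $J$ of positions, let $\omega_i(J)$ be the sum of $\log\#W$ over the blocks $W$ of $Q_i$ that meet $J$. Then words of $Q_i$ have at most $e^{\omega_i(J)+O(1)}$ distinct subwords at $J$. Moreover, $\omega_i(J)$ is additive in $J$, up to an error $O(1)$ for each interval.

\subsection{Counting the Words}

Suppose that a band has both ends on the same cell, and that $\iota$ is a reflection. If necessary, cut the band at the fixed point of $\iota$, so that its ends lie on opposite sides of that point.

We now call one end of each band {\em late} and the other {\em early}. If the two cells differ, then the late end is the one on the cell of larger index. Otherwise the late end is the one lying further along the word, with an arbitrary choice if the shift is zero.

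There are $O(1)$ bands. By the pigeonhole principle we can choose an integer $\Lambda$ between $L^{1/3}$ and $L^{1/2}$, depending only on the pattern, such that no shift has absolute value strictly between $\Lambda/\log L$ and $\Lambda$. Cut the word $w_i$ of each $c_i$ into consecutive {\em chunks} of length $\Lambda$, the last possibly shorter. We reveal the chunks in order, first by $i$ and then from left to right. By (F1), a chunk is determined by the element of $H$ that it represents.

\begin{lemma}\label{le_chunk}
Let $J$ be a chunk of $c_i$. Given the pattern and the previous chunks, the logarithm of the number of possibilities for $J$ is at most each of the following:
\begin{enumerate}
\item $b|J|$;
\item $\frac12\bigl(\omega_i(J)+\omega_{i'}(\iota J)\bigr)+O(1)$, if $J$ lies in an end of a band whose other end is on $c_{i'}$;
\item $o(\Lambda)$, if $J$ lies in the late end of a band.
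\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is trivial. For the second, the logarithm is at most $\omega_i(J)+O(1)$. By \eqref{eq_band} it is also at most $\omega_{i'}(\iota J)+O(1)$, and we take the average. This uses only the box $Q_{i'}$, and not the word of $c_{i'}$.

For the third, suppose first that the band is not parallel, or has shift at least $\Lambda$ in absolute value. Then $\iota J$ lies in chunks that have already been revealed, and \eqref{eq_band} leaves $O(1)$ possibilities.

Otherwise the band is parallel with shift at most $\Lambda/\log L$ in absolute value, and with offset $g\ne1$. Let $J=[p,p']$, and let $w(p)$ denote the prefix of $w_i$ of length $p$. The elements
$$
h=w(p)^{-1}g\,w(p),\qquad h'=w(p')^{-1}g\,w(p')
$$
are nontrivial, and have length at most $D+\Lambda/\log L+O(1)$. So there are $e^{o(\Lambda)}$ choices for the pair $h,h'$. The chunk $w_i[p,p']$ conjugates $h$ to $h'$, and hence lies in a specified coset of the centralizer of $h$. By (F4), this coset has $O(\Lambda)$ elements of length at most $\Lambda$.
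\end{proof}

Let $\rho_i$ be the sum, over the chunks of $c_i$, of the best bound that Lemma~\ref{le_chunk} provides. It depends only on the pattern. For each $j$, the tuple $(w_1,\ldots,w_j)$ therefore lies in a set, determined by the pattern, of size at most $e^{\rho_1+\cdots+\rho_j}$.

We claim that
\begin{equation}\label{eq_words}
\sum_im_i\rho_i\le\frac12\sum_im_i\omega_i+bu+o(L).
\end{equation}
The left side is a sum over pairs consisting of a face of $\cS$ and a chunk of its word. There are $O(L/\Lambda)$ such pairs, and we split them into three classes.
\begin{itemize}
\item Chunks within a late end on that face contribute $o(L)$ in total, by bound (3).
\item Chunks within the early end $I$ of a band cont\-rib\-ute at most $\frac12(\omega_i(I)+\omega_{i'}(\iota I))+o(L)$, by bound (2). The ends on each face have disjoint interiors, so the sum over all bands is at most $\frac12\sum_im_i\omega_i+o(L)$.
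\item The remaining chunks have total length at most $u+O(\Lambda)$, and we use bound (1).
\end{itemize}
This proves \eqref{eq_words}.

\subsection{Counting the Rounds and Vertices}

For each vertex $v$ of the cells $c_i$, let $M_v$ be the largest $m_i$ among the $c_i$ containing $v$. Define $M_\kappa$ similarly for each round $\kappa$ that contains some $c_i$. Let $a_v$ be the parameter $a$ of the gadget of $v$.

Let $N_v$ be the number of spoke sides labelled $z_v$ on faces of $\cS$, and let $s_v$ be the number of these counted by $s$. The diagram is reduced, so a corridor always joins different cells. Hence $M_v\le s_v+(N_v-M_v)$, that is, $M_v\le(N_v+s_v)/2$. Each face has two spoke sides. In the gadget of $c_i$ we have $\log(2a)\le\frac12(\omega_i-\log R)+1$. It follows that
\begin{equation}\label{eq_vertices}
\sum_vM_v\log(2a_v)\le\frac12\sum_im_i\omega_i-\frac n2\log R+bsL+O(1).
\end{equation}

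The corridors arrange the faces of $\cS$ into cycles and $s/2$ paths. Each of these traces a non-backtracking walk in a single round, which is a simple graph. In such a walk, two successive uses of an edge are separated by at least two other steps. So a given cell occupies at most a third of a cycle, and at most $(\ell+2)/3$ places in a path of $\ell$ faces. Hence
\begin{equation}\label{eq_rounds}
\sum_\kappa M_\kappa\le\frac n3+s.
\end{equation}

\subsection{The Union Bound}

For each pattern and each $1\le m\le m_1$, put
$$
\Phi_m=\sum_{\kappa:\,M_\kappa\ge m}\log R+\sum_{v:\,M_v\ge m}\log(2a_v)+\sum_{i:\,m_i\ge m}(\rho_i-\omega_i).
$$
The cells with $m_i\ge m$ form an initial segment $c_1,\ldots,c_j$. The first two sums bound the logarithm of the number of ways to place these cells in their gadgets.

Fix such a placement. The probability that its $j$ distinct cells receive any specified words is at most $O(1)e^{-\omega_1-\cdots-\omega_j}$. This is because the words come from independent uniform injections into targets, and each target has at least $R$ elements and at least half the size of its box. Consequently the probability that the pattern occurs in some reduced diagram is at most $O(1)e^{\Phi_m}$, for each $m$.

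Take a union bound over the patterns. With probability tending to one, every pattern that occurs satisfies $\Phi_m\ge-(n_1+1)\theta L$ for all $m\le m_1$. Since $m_1\le n_1$, this gives
$$
\sum_m\Phi_m\ge-2n_1^2\theta L=-\eta L/24.
$$
On the other hand, by \eqref{eq_words}, \eqref{eq_vertices} and \eqref{eq_rounds},
\begin{align*}
\sum_m\Phi_m&=\sum_\kappa M_\kappa\log R+\sum_vM_v\log(2a_v)+\sum_im_i(\rho_i-\omega_i)\\
&\le-\frac{\eta nL}6+(b+1)(sL+u)+o(L).
\end{align*}
As $n\ge1$, for large $L$ we obtain $\eta nL/12\le(b+1)(sL+u)$. This is \eqref{eq_count}, and Proposition~\ref{pr_count} is proved. \qed

\section{Proof of the Box Theorem}\label{se_end}

It remains to prove \eqref{eq_goal}. We work with an outcome for which Proposition~\ref{pr_count} holds. The value of $n_1$ is fixed in Subsection~\ref{su_constants}.

\subsection{Small Reduced Diagrams}

Consider a reduced diagram with at most $n_1$ faces, of which $n$ are relation faces. Suppose that its boundary has $k$ edges, of which $k'$ are spokes, and that the other boundary labels have total length $\ell$ in $H$. For a sphere, $k=k'=\ell=0$.

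The $t$-sides have total length $o(L)$. So if $\cS$ is the set of all relation faces, then \eqref{eq_long} gives $u(\cS)\le\ell+2\gamma L$, and clearly $s(\cS)\le k'$. By \eqref{eq_count},
\begin{equation}\label{eq_small}
n\le C_0(k'+\ell/L)+1/2\le C_0k+1/2.
\end{equation}

Next let $\cS$ be the set of relation faces that are not connected to the boundary by a chain of relation faces, corridors and short leaves. Then $s(\cS)=0$ and $u(\cS)\le2\gamma L$. Hence $\#\cS\le1/2$, and $\cS$ is empty.

For a disc, we can therefore choose $n$ disjoint arcs, each a short leaf or an arc along a corridor, that join the relation faces and the boundary into a tree. Remove the relation faces and cut along these arcs. We obtain a disc that maps to $X$. Its boundary consists of $O(n+k)$ segments, each labelled by a spoke or an element of $S$, with an absolute implied constant.

Refill this disc by Lemma~\ref{le_fill}, and glue the relation faces back. The edges that were subdivided by the arcs are repaired with $O(n)$ more triangles. By \eqref{eq_small},
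\begin{equation}\label{eq_local}
\text{the boundary word has area at most }C_2k,
\end{equation}
where $C_2\ge1$ depends only on $C_0$ and $C_1$. In particular, $C_2$ does not depend on $n_1$.

\subsection{The Order of the Constants}\label{su_constants}

Let $n_0$ and $C'$ be given by (F7) for $C=C_2$. In Subsection~\ref{su_asph} we meet a constant $n_2$ that depends only on $C'$. Choose
$$
n_1\ge\varphi\bigl(C_3\max(n_0,C',n_2)\bigr),
$$
where the absolute constant $C_3$ allows for thickening. Then $n_1$ depends only on $H$ and $\eta$, and therefore so does $\theta=\eta/(48n_1^2)$. Finally, given $L_0$, we take $L$ sufficiently large.

\subsection{Hyperbolicity and Injectivity}

Consider a trivial word of length $k\ge1$ and area at most $n_0$. If $k\ge n_0$, then its area is certainly at most $C_2k$. Otherwise, by Lemma~\ref{le_reduce}, it bounds a reduced diagram with at most $n_1$ faces, and \eqref{eq_local} gives the same bound. By (F7), every trivial word has area at most $C'$ times its length. So $\Pi$ is hyperbolic.

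Suppose that $h\in E^{-1}E$ is trivial in $\Pi$. As a word of length one in $S$, it has area at most $C'$. It therefore bounds a reduced diagram with at most $n_1$ faces. For large $L$, \eqref{eq_small} gives $n\le C_0|h|/L+1/2<1$. So there are no relation faces, and $h=1$ in $H$. Thus $E$ injects into $\Pi$.

\subsection{Asphericity}\label{su_asph}

Let $Z$ be the Cayley $2$-complex of our presentation of $\Pi$. Its $1$-skeleton is hyperbolic, with a constant that depends only on $C'$. So its Rips complex is contractible at a scale $d$ that depends only on $C'$ \cite[III.$\Gamma$.3]{BH}.

Map the $2$-skeleton of the Rips complex to $Z$, sending edges to geodesics and triangles to diagrams of area at most $3dC'$. A $2$-cycle of $Z$ gives a $2$-cycle of the Rips complex, and the latter bounds a sum of tetrahedra. The original cycle is therefore a sum of spheres of two kinds: images of boundaries of tetrahedra, and spheres that compare a face of $Z$ with its image under the round trip. Hence $H_2(Z)=\pi_2(Z)$ is generated by spherical diagrams with at most $n_2$ faces, where $n_2$ depends only on $C'$.

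The natural map $\pi_2(Z)\to\pi_2(Y)$ is onto. Indeed, Lemma~\ref{le_fill} gives a map from $Y$ to the presentation complex. Its composite with the natural map back to $Y$ is homotopic to the identity, because $X$ is aspherical.

By Lemma~\ref{le_reduce}, each of the generating spheres is homotopic in $Y$ to a reduced spherical diagram with at most $n_1$ faces. By \eqref{eq_small}, this diagram has no relation faces. It thus maps into $X$ and is null-homotopic. Hence $\pi_2(Y)=0$.

This establishes \eqref{eq_goal}. Together with Lemma~\ref{le_norm}, it proves Theorem~\ref{th_box}, and therefore Theorems~\ref{th_quot}, \ref{th_first} and~\ref{th_second}. \qed

\end{document}
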